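# Brauer characters and fields of rationality of automorphic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shin and Templier conjectured that a reductive group over a number field has only finitely many discrete automorphic representations with a given infinitesimal character, unramified outside a given finite set, and with field of rationality of bounded degree. They proved this for general linear and quasi-split classical groups. We prove it for every connected reductive group. The tool is the Galois action on characters of a $p$-adic group. For an irreducible representation of level $p^n$, complex or $\ell$-modular, we show that the values of its character (in the modular case, the Brauer character introduced by Dat) on pro-$p$ subgroups generate the cyclotomic field of conductor $p^n$, up to bounded degree. We also deduce a finiteness theorem for cohomology modulo $\ell$, and a power saving in the count of cohomological representations with small field of rationality.

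## 1 Statement of the results

Let $\mathbf G$ be a connected reductive group over a number field $E$ with adèle ring $\mathbb A$. Fix a closed embedding $\mathbf G\subset \mathrm{GL}_N$.

For a representation $\pi$ over a field $C$ and $\tau\in\mathrm{Aut}(C)$, put $\pi^\tau=\pi\otimes_{C,\tau}C$. When $C=\mathbb C$, the *field of rationality* $\mathbb Q(\pi)$ is the fixed field of $\{\tau:\pi^\tau\simeq\pi\}$. For an automorphic representation this definition is applied to the finite part. Thus $\mathbb Q(\pi_v)\subset\mathbb Q(\pi)$ for every finite place $v$.

### 1.1 Two problems on fields of rationality

**1.1.1 *Finiteness.*** Fix a finite set $S$ of finite places, a compact open subgroup $K^S$ of $\mathbf G(\mathbb A_f^S)$, and an infinitesimal character. Let $\Pi$ be the set of classes of irreducible subrepresentations of the space of automorphic forms which have this infinitesimal character and a nonzero $K^S$-fixed vector. No condition is imposed at $S$, so $\Pi$ is usually infinite.

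**Conjecture** (Shin–Templier [ST]). *For every $A$, only finitely many discrete $\pi\in\Pi$ satisfy $[\mathbb Q(\pi):\mathbb Q]\le A$.*

For weight two newforms and $A=1$, this is the finiteness of the set of isogeny classes of elliptic curves over $\mathbb Q$ with good reduction outside $S$.

Shin and Templier prove the conjecture for $\mathrm{GL}_n$ and for quasi-split classical groups. They pass to Galois representations through the local Langlands correspondence and endoscopic transfer, and these tools are not available for a general group. To our knowledge the general case has remained open.

**1.1.2 *Growth.*** Serre [Se1] showed that modular eigenforms with Hecke field of bounded degree have density zero as the level grows, provided the level stays prime to a fixed prime. Binder [Bi1] removed this proviso. Shin and Templier proved a density zero statement for principal congruence subgroups of quasi-split classical groups, under local conditions on the levels. Binder [Bi2] went further for unitary groups. One would like such a statement for all groups and all principal levels, with a rate.

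### 1.2 Main results

**1.2.1 *Brauer characters.*** Dat [Da] attaches to an $\ell$-modular representation of a $p$-adic group a character with values in characteristic zero. It is obtained by lifting eigenvalues on spaces of invariants, and it is computed by a Lefschetz formula on the building. An earlier construction by Vignéras is the appendix of [Da], and local expansions are studied by Tsai [Ts].

Dat uses this character to carry congruences through the Jacquet–Langlands correspondence. We use his Lefschetz formula for the upper bound in Theorem A. For the lower bound, we compare a representation with its Galois conjugates through its Brauer character on pro-$p$ subgroups, which over $\mathbb C$ is the ordinary character. An automorphism of the coefficient field, Frobenius included, acts on the Brauer character through a power map $g\mapsto g^a$. Near the identity this map is a dilation of the Lie algebra. We show that a representation of large level cannot be invariant under a dilation that is far from a root of unity.

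**1.2.2 *The local theorem.*** Let $F$ be a finite extension of $\mathbb Q_p$ with ring of integers $\mathcal O$. Let $G\subset \mathrm{GL}_N(F)$ be the group of points of a closed connected reductive $F$-subgroup. Put
$$K_n=G\cap(1+p^nM_N(\mathcal O)).$$
Let $C$ be $\mathbb C$, or $\overline{\mathbb F}_\ell$ with $\ell\ne p$.

The *level* $n(\pi)$ of an irreducible smooth $C$-representation $\pi$ is the least $n\ge1$ with $\pi^{K_n}\neq0$. Its *wild field* $\mathbb Q^{w}(\pi)\subset\mathbb Q(\mu_{p^\infty})$ is the field generated by the values of its Brauer character on pro-$p$ subgroups; see 2.1.1.

Write $\mathbb B_{p,m}$ for the layer of degree $p^m$ in the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$, with $\mathbb B_{p,m}=\mathbb Q$ for $m\le0$.

**Theorem A.** *There is a constant $c$, depending only on $G\subset\mathrm{GL}_N(F)$, such that every irreducible smooth $C$-representation $\pi$ of $G$ satisfies*
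$$\mathbb B_{p,\,n(\pi)-c}\ \subset\ \mathbb Q^w(\pi)\ \subset\ \mathbb Q(\mu_{p^{n(\pi)+c}}).$$

**Corollary.**

1. *If $C=\mathbb C$, then $\mathbb Q(\pi)\supset\mathbb B_{p,n(\pi)-c}$.*
2. *If $C=\mathbb C$, the centre of $G$ is compact and $\pi$ is supercuspidal, then $[\mathbb Q(\pi):\mathbb Q]$ lies between two positive constant multiples of $p^{n(\pi)}$.*
3. *If $C=\overline{\mathbb F}_\ell$ and $\pi$ is isomorphic to its twist by the $f$-th power of Frobenius, then $n(\pi)\le v_p(f)+c_\ell$, where $c_\ell$ does not depend on $\pi$ or $f$.*

The proofs are in 2.1.3 and 2.3. There is no restriction on $p$ or on the ramification of $G$, and no classification of representations is used.

For classical newforms, cyclotomic subfields of this kind were found by Brumer [Br]. The theorem fails over $\mathbb F_q((t))$, whose multiplicative group has characters of order $p$ and of arbitrarily large conductor.

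**1.2.3 *Finiteness in characteristic zero.*** The next result is proved in 3.1.1.

**Theorem B.** *Let $m\geq1$. There are only finitely many $\pi\in\Pi$ such that, for every prime $p$ below $S$, the field $\mathbb Q(\pi)$ does not contain $\mathbb B_{p,m}$. In particular, the conjecture of Shin and Templier holds for every connected reductive group over every number field.*

So the degree need not be bounded. For example, it suffices that $\mathbb Q(\pi)$ be a number field that is at most tamely ramified at the primes below $S$.

**1.2.4 *Finiteness modulo $\ell$.*** Let $Y_K$ be the locally symmetric space of level $K$. Assume that no place of $S$ divides $\ell$. Assume also that $K^S=K_\ell K^{S,\ell}$ is small enough for every $K^SK_S$ to be neat. Put $G_S=\prod_{v\in S}\mathbf G(E_v)$, and let $\mathbb T$ be the Hecke algebra of $K^{S,\ell}$ over $\overline{\mathbb F}_\ell$.

For a finite-dimensional smooth $\overline{\mathbb F}_\ell$-representation $M$ of $K_\ell$, put
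$$H(M)=\varinjlim_{K_S}H^*(Y_{K^SK_S},M).$$
This is an admissible representation of $G_S$ with a commuting action of $\mathbb T$. Its simple subquotients have the form $(\bigotimes_{v\in S}\pi_v)\otimes\lambda$, with $\lambda$ a simple $\mathbb T$-module.

**Theorem C.** *Fix $f\ge1$. As $M$ varies, the modules $H(M)$ have only finitely many classes of simple subquotients in which every $\pi_v$ is isomorphic to its twist by the $f$-th power of Frobenius.*

This is proved in 3.1.2. It is an automorphic counterpart of the Hermite–Minkowski theorem. It applies to torsion classes for which no Galois representation is known.

**1.2.5 *Growth.*** Now suppose that $\mathbf G$ is semisimple and nontrivial. Let $K=\mathbf G(\mathbb A_f)\cap \mathrm{GL}_N(\widehat{\mathcal O}_E)$, and let $K(\mathfrak n)$ be its principal congruence subgroups.

Fix an algebraic complex representation $\xi$ of $\mathrm{Res}_{E/\mathbb Q}\mathbf G$. Let $m(\pi)$ be the multiplicity of an irreducible representation $\pi$ of $\mathbf G(\mathbb A_f)$ as a subquotient of $\varinjlim H^*(Y_{K(\mathfrak n)},\xi)$. Put
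$$b(\mathfrak n)=\dim H^*(Y_{K(\mathfrak n)},\xi),\qquad b_A(\mathfrak n)=\sum_{[\mathbb Q(\pi):\mathbb Q]\le A}m(\pi)\dim\pi^{K(\mathfrak n)} .$$
Let $\omega(\mathfrak n)$ be the number of prime ideals dividing $\mathfrak n$.

**Theorem D.** *There are constants $c,c'$ such that, for all $A\ge1$ and all $\mathfrak n$,*
$$b_A(\mathfrak n)\le c'\,(2A)^{c\,\omega(\mathfrak n)}\,(\mathrm N\mathfrak n)^{-1/2}\,[K:K(\mathfrak n)].$$
*If $\mathbf G(E\otimes\mathbb R)$ has discrete series and $\xi\neq0$, then $b_A(\mathfrak n)/b(\mathfrak n)\ll_{A,\varepsilon}(\mathrm N\mathfrak n)^{-1/2+\varepsilon}$ for $\mathrm N\mathfrak n$ large.*

This is proved in 3.2. In the discrete series case it shows more for levels with boundedly many prime factors. There is $\delta>0$ such that all but a vanishing proportion of the cohomology has $[\mathbb Q(\pi):\mathbb Q]>(\mathrm N\mathfrak n)^\delta$.

As in [ST], the field $\mathbb Q(\pi)$ takes the ramified components into account. It is the field of the unramified Hecke eigenvalues when strong multiplicity one holds. Our method does not settle the following stronger problem.

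**Question.** Does Theorem B remain true for the field of rationality of $\bigotimes_{v\notin S}\pi_v$?

## 2 Brauer characters and cyclotomic fields

In this section we keep the notation of 1.2.2. We first bound the wild field from above by means of the building. We then bound it from below by a Fourier expansion of the Brauer character.

Throughout, $(\pi,V)$ is an irreducible smooth $C$-representation of $G$. It is admissible [Vi, II.2.8].

### 2.1 The Brauer character on pro-$p$ subgroups

**2.1.1 *Definitions.*** Fix an isomorphism $\iota:\mu_{p^\infty}(C)\to\mu_{p^\infty}(\mathbb C)$, equal to the identity if $C=\mathbb C$. Let $u$ be an automorphism of $p$-power order of a finite-dimensional $C$-vector space. We write $\widetilde{\mathrm{tr}}(u)$ for the sum of the images under $\iota$ of its eigenvalues.

For a finite $p$-group, $\widetilde{\mathrm{tr}}$ identifies classes of $C$-representations with complex characters [Se2, §15.5]. Dimensions of spaces of invariants and of homomorphisms are given by the usual inner products.

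We define $\mathbb Q^w(\pi)$ as the field generated by the numbers $\widetilde{\mathrm{tr}}(g\mid V^H)$. Here $H\subset J$ are open pro-$p$ subgroups of $G$, with $H$ normal in $J$, and $g\in J$.

For $a\in\mathbb Z_p^\times$, let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$ of $\mathbb Q(\mu_{p^\infty})$. Put
$$\Gamma(\pi)=\{a\in\mathbb Z_p^\times:\ \sigma_a\text{ is trivial on }\mathbb Q^w(\pi)\}.$$

**2.1.2 Lemma.** *Suppose that $\tau\in\mathrm{Aut}(C)$ acts on $\mu_{p^\infty}(C)$ by $\zeta\mapsto \zeta^a$. If $\pi^\tau\simeq\pi$, then $a\in\Gamma(\pi)$. In particular $\mathbb Q^w(\pi)\subset\mathbb Q(\pi)$ when $C=\mathbb C$.*

*Proof.* The eigenvalues of $g$ on $(V^\tau)^H$ are the $a$-th powers of its eigenvalues on $V^H$. Hence
$$\widetilde{\mathrm{tr}}(g\mid (V^\tau)^H)=\widetilde{\mathrm{tr}}(g^a\mid V^H)=\sigma_a\,\widetilde{\mathrm{tr}}(g\mid V^H).\qquad\square$$

**2.1.3 *The upper bound in Theorem A.*** For a facet $\sigma$ of the reduced building of $G$, let $U^{(e)}_\sigma$ be the pro-$p$ groups of Schneider and Stuhler [SS, I.2]. They are normal in the stabilizer of $\sigma$.

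Fix a closed chamber. These groups are defined by valuations of coordinates, so they differ from the congruence filtration by a bounded shift. More precisely, there is $c_1$ such that for every $n\geq 1$ one can choose $e$ with
$$K_{n+c_1}\subset U_\sigma^{(e)}\subset K_n$$
for all facets $\sigma$ of that chamber. Take $n=n(\pi)$ and write $U_\sigma=U_\sigma^{(e)}$. Since $V$ is irreducible, it is the sum of the $V^{U_x}$ over all vertices $x$.

The compact elements in the stabilizer of $\sigma$ form a compact group $P_\sigma$. For $\sigma$ in our chamber, $P_\sigma$ has an open normal subgroup contained in $K_2$. Moreover, the $p$-th power of an element of $K_m$ lies in $K_{m+1}$. So there are integers $M_0$ and $c_2$, independent of $\pi$ and with $M_0$ prime to $p$, such that
$$g^{M_0p^{\,n+c_2}}\in U_\sigma\qquad(g\in P_\sigma).\tag{1}$$
By conjugation, (1) holds for every facet.

Let $H\subset J$ be as in 2.1.1. Choose a finite convex $J$-stable subcomplex $\Sigma$ such that $V_\Sigma=\sum_{x\in\Sigma}V^{U_x}$ contains $V^H$. By Meyer and Solleveld [MS, Theorem 2.4], the chain complex of $\Sigma$ with coefficients $\sigma\mapsto V^{U_\sigma}$ is a resolution of $V_\Sigma$. As in [Da, §2.1], this gives for $g\in J$
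$$\widetilde{\mathrm{tr}}(g\mid V_\Sigma)=\sum_{\sigma\subset\Sigma,\ g\sigma=\sigma}(-1)^{\dim\sigma}\epsilon_\sigma(g)\,\widetilde{\mathrm{tr}}(g\mid V^{U_\sigma}),$$
where $\epsilon_\sigma$ is the orientation character.

By (1), every term lies in $\mathbb Q(\mu_{p^{n+c_2}})$. Finally, $\widetilde{\mathrm{tr}}(g\mid V^H)$ is the average of $\widetilde{\mathrm{tr}}(gh\mid V_\Sigma)$ over $h\in H$. It therefore lies in the same field. $\square$

### 2.2 The spectrum of a representation

**2.2.1 *Reminders on the orbit method.*** Let $\mathfrak g\subset M_N(F)$ be the Lie algebra of $G$, and put $\mathfrak L=\mathfrak g\cap M_N(\mathcal O)$. For $n\ge2$, and for $n\geq1$ if $p$ is odd, the exponential is an isometry from $p^n\mathfrak L$ onto $K_n$. It preserves Haar measures.

The invariant form $B(X,Y)=\mathrm{tr}(XY)$ is nondegenerate on $\mathfrak g$. Fix a complex character $\psi$ of $\mathbb Q_p$ with kernel $\mathbb Z_p$, and put
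$$\langle X,Y\rangle=\psi(\mathrm{tr}_{F/\mathbb Q_p}B(X,Y)).$$
The dual of a lattice $\Lambda$ for this pairing is written $\Lambda^\perp$.

We use the following form of Kirillov's formula. It is due to Howe [Ho]; see also [HC, §17], and [JZ], [BS, §2] for the range of $k$.

**Fact.** *There is an integer $k$, equal to $1$ if $p\ge5$ and at least $2$ otherwise, with the following property. Put $L=2p^k\mathfrak L$. For every irreducible complex character $\chi$ of $K_k$, there are a $K_k$-orbit $\Omega_\chi\subset\mathfrak g/L^\perp$ and a constant $b_\chi>0$ such that*
$$\chi(\exp Y)=b_\chi\sum_{X\in\Omega_\chi}\langle X,Y\rangle\qquad(Y\in L).\tag{2}$$

The restriction of $V$ to $K_k$ is semisimple. Let $\chi$ run through the Brauer characters of its irreducible constituents. The *spectrum* $\mathrm{Sp}(\pi)\subset\mathfrak g$ is the union of all the cosets belonging to the orbits $\Omega_\chi$.

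**2.2.2 Lemma.**

1. *Let $\Lambda\subset L$ be a lattice such that $\exp\Lambda$ is a subgroup. Then $V^{\exp\Lambda}\ne0$ if and only if $\mathrm{Sp}(\pi)$ meets $\Lambda^\perp$.*
2. *If $X,X'\in\mathrm{Sp}(\pi)$, then $\mathrm{Ad}(g)(X+L^\perp)$ meets $X'+L^\perp$ for some $g\in G$.*
3. *If $a\in\Gamma(\pi)$, then $a\,\mathrm{Sp}(\pi)=\mathrm{Sp}(\pi)$.*

*Proof.* (1) By (2), the average of $\chi$ over $\exp \Lambda$ is $b_\chi$ times the number of elements of $\Omega_\chi$ lying in $\Lambda^\perp/L^\perp$.

(2) This is Howe's intertwining argument, applied to Brauer characters. Let $W,W'$ be irreducible $K_k$-summands of $V$, with characters $\chi,\chi'$ whose orbits contain $X,X'$. Fix a $K_k$-equivariant projection $V\to W'$. The translates of $W$ span $V$, so some $\pi(g)W$ has nonzero image in $W'$.

Thus ${}^g\chi$ and $\chi'$ have nonzero inner product on the group
$$\exp L\cap g(\exp L)g^{-1}=\exp(L\cap\mathrm{Ad}(g)L).$$
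By (2), this inner product is a positive multiple of the number of pairs $(X_1,X_1')\in\Omega_\chi\times\Omega_{\chi'}$ such that
$$\mathrm{Ad}(g)X_1-X_1'\in(L\cap\mathrm{Ad}(g)L)^\perp=L^\perp+\mathrm{Ad}(g)L^\perp .$$
So such a pair exists. Multiplying $g$ on both sides by elements of $K_k$, we may take it to be $(X,X')$.

(3) The automorphism $\sigma_a$ fixes the Brauer character of $K_k$ on every $V^{K_n}$ with $n\geq k$. It therefore permutes the constituents $\chi$. Formula (2) gives $\Omega_{\sigma_a\chi}=a\,\Omega_\chi$. $\square$

Parts 2 and 3 together give the relation on which the rest of the paper depends:
$$X\in\mathrm{Sp}(\pi),\ a\in\Gamma(\pi)\ \Longrightarrow\ X+Z\text{ is conjugate to }aX+Z'\text{ for some }Z,Z'\in L^\perp.\tag{3}$$

### 2.3 The lower bound

Let $P_1,\dots,P_N$ be the coefficients of the characteristic polynomial on $\mathfrak g\subset M_N(F)$. The polynomial $P_j$ is $G$-invariant and homogeneous of degree $j$. We normalize the absolute value of $F$ by $|p|=p^{-1}$.

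**2.3.1 Lemma.** *There are $\eta>0$ and $g_1,\dots,g_s\in G$ such that every $Y\in L^\perp$ satisfies at least one of the following conditions:*

- *$|P_j(Y)|\ge\eta$ for some $j$;*
- *$\mathrm{Ad}(g_i)Y\in pL^\perp$ for some $i$.*

*Proof.* The common zeros of the $P_j$ are the nilpotent elements. By the Jacobson–Morozov theorem, each of them has conjugates arbitrarily close to $0$. So the open sets $\mathrm{Ad}(g)^{-1}(pL^\perp)$ cover the compact set of nilpotent elements of $L^\perp$.

Choose a finite subcover. On its complement in $L^\perp$, which is compact, the continuous function $\max_j|P_j|$ does not vanish. $\square$

**2.3.2 *End of the proof of Theorem A.*** Let $m\ge0$ be least such that $\mathrm{Sp}(\pi)$ meets $p^{-m}L^\perp$. By Lemma 2.2.2(1), $m$ is also least such that $V^{\exp(p^mL)}\ne0$. Hence $|m-n(\pi)|\le k+1$.

After enlarging $c$, we may assume that $m\geq 1$ and that $m$ is so large that
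$$\Lambda_i:=p^{m-1}\mathrm{Ad}(g_i)^{-1}L\subset L\qquad(1\le i\le s).$$
Choose $X\in\mathrm{Sp}(\pi)\cap p^{-m}L^\perp$, and put $Y=p^mX$.

We first show that $Y$ is far from the nilpotent cone. This step is the familiar lowering of a degenerate type, as in [MP]. Suppose that $\mathrm{Ad}(g_i)Y\in pL^\perp$. Then $X\in\Lambda_i^\perp$, so $V$ has a nonzero vector fixed by
$$\exp\Lambda_i=g_i^{-1}\exp(p^{m-1}L)\,g_i.$$
Its translate by $g_i$ contradicts the minimality of $m$. By Lemma 2.3.1, there is therefore an index $j$ with $|P_j(Y)|\ge\eta$.

Now let $a\in\Gamma(\pi)$. By (3),
$$P_j(Y+p^mZ)=P_j(aY+p^mZ')$$
for some $Z,Z'\in L^\perp$. The $P_j$ are Lipschitz on $L^\perp$, with a constant $c_3$ say. Since $P_j(aY)=a^jP_j(Y)$, we get
$$|a^j-1|\,\eta\le|a^j-1|\,|P_j(Y)|\le c_3\,p^{-m}.$$
Consequently $a^{N!}\equiv1\pmod{p^{m-c_4}}$, with $c_4$ independent of $\pi$ and $a$.

The Galois group of the cyclotomic $\mathbb Z_p$-extension is $\mathbb Z_p^\times/\text{torsion}\simeq\mathbb Z_p$. The congruence shows that $\sigma_a^{N!}$ is trivial on $\mathbb B_{p,m-c_4-2}$. So $\sigma_a$ is trivial on $\mathbb B_{p,\,m-c_4-2-v_p(N!)}$. This holds for all $a\in\Gamma(\pi)$, so that field is contained in $\mathbb Q^w(\pi)$. $\square$

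**2.3.3 *Proof of the Corollary.*** Part 1 follows from Theorem A and Lemma 2.1.2.

For part 3, Lemma 2.1.2 gives $\ell^f\in\Gamma(\pi)$. So $\sigma_\ell^f$ is trivial on $\mathbb B_{p,n(\pi)-c}$. The image of $\ell$ in $\mathbb Z_p^\times/\text{torsion}\simeq\mathbb Z_p$ is nonzero, of valuation $t$ say. Hence $n(\pi)-c\le v_p(f)+t$.

For part 2, only the upper bound remains. Use the notation of 2.1.3, and let $\tau\in\mathrm{Aut}(\mathbb C)$ fix the roots of unity of order dividing $M_0p^{n+c_2}$. By (1), the representations $V^{U_\sigma}$ and $(V^\tau)^{U_\sigma}$ of $P_\sigma$ are isomorphic for every $\sigma$.

Since the centre is compact, the supercuspidal representation $\pi$ is projective. The resolution of [SS, II.3] then gives, for every admissible $V'$,
$$\dim\mathrm{Hom}_G(V,V')=\sum_{\sigma\bmod G}(-1)^{\dim\sigma}\dim\mathrm{Hom}_{P_\sigma}(V^{U_\sigma}\otimes\epsilon_\sigma,\,V'^{\,U_\sigma}).$$
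The right side takes the same value for $V'=V$ and for $V'=V^\tau$. Thus $\pi^\tau\simeq\pi$, and so $\mathbb Q(\pi)\subset\mathbb Q(\mu_{M_0p^{n+c_2}})$. $\square$

## 3 Automorphic representations

We return to the group $\mathbf G$ over $E$. The results of Section 2 apply to each $\mathbf G(E_v)\subset\mathrm{GL}_N(E_v)$.

### 3.1 Proof of the finiteness statements

**3.1.1 *Proof of Theorem B.*** Let $\pi$ satisfy the condition of the theorem, and let $v\in S$ lie above $p$. Part 1 of the Corollary gives
$$\mathbb B_{p,n(\pi_v)-c_v}\subset\mathbb Q(\pi_v)\subset\mathbb Q(\pi).$$
Hence $n(\pi_v)<m+c_v$. So there is a compact open subgroup $J\subset G_S$, independent of $\pi$, such that $\pi$ has a nonzero vector fixed by $K^SJ$.

We now use two theorems of Harish-Chandra. First, there are only finitely many irreducible Harish-Chandra modules with a given infinitesimal character. So there is a finite set of $K_\infty$-types such that each $\pi_\infty$ contains one of them. Second, automorphic forms with given level, given $K_\infty$-type and given infinitesimal character form a finite-dimensional space [BJ, 1.7 and 4.3].

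Each of our representations therefore meets one fixed finite-dimensional space nontrivially. Pairwise non-isomorphic irreducible subrepresentations are linearly independent, so there are finitely many.

For the conjecture, choose $m$ with $2^m>A$. A field of degree at most $A$ contains no $\mathbb B_{p,m}$. $\square$

**3.1.2 *Proof of Theorem C.*** By part 3 of the Corollary, the levels $n(\pi_v)$ are bounded in terms of $f$. So each subquotient $\Xi$ under consideration has nonzero invariants under a fixed group $J=\prod_{v\in S}J_v$. Here $J_v$ is open and pro-$p$, for the prime $p\neq\ell$ below $v$.

The pro-order of $J$ is prime to $\ell$. Taking $J$-invariants is therefore exact, and $H(M)^J=H^*(Y_{K^SJ},M)$. Thus $\Xi^J$ is a simple subquotient of this finite-dimensional module over $\mathcal H(G_S,J)\otimes\mathbb T$. It determines $\Xi$.

By the long exact sequences in cohomology, $\Xi^J$ already occurs for some irreducible $M$. There are finitely many irreducible $M$, because $K_\ell$ has an open normal pro-$\ell$ subgroup, and this subgroup acts trivially on each of them. $\square$

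### 3.2 Representations with small field of rationality are sparse

In this subsection $\mathbf G$ is semisimple and nontrivial. For a finite place $v$, let $\varpi$ be a uniformizer and $q$ the cardinality of the residue field. Let $K_v(n)$ be the subgroup of $K_v$ of elements congruent to $1$ modulo $\varpi^n$.

Let $\mathcal R_v(n,A)$ be the set of irreducible representations of $K_v/K_v(n)$ that occur in some irreducible complex representation $\pi$ of $\mathbf G(E_v)$ with $[\mathbb Q(\pi):\mathbb Q]\le A$. Its Plancherel mass is
$$\mu_v(n,A)=\frac1{[K_v:K_v(n)]}\sum_{\rho\in\mathcal R_v(n,A)}(\dim\rho)^2 .$$

**3.2.1 Proposition.** *There is a constant $c$, independent of $v$, $n\ge1$ and $A\ge1$, such that $\mu_v(n,A)\le(2A)^c\,q^{-n/2}$.*

We need an elementary estimate.

**3.2.2 Lemma.** *Let $Q$ be a nondegenerate quadratic form over $E_v$ in $d\ge3$ variables, and let $\Lambda$ be an $\mathcal O_v$-lattice. For $t\in\mathbb Z$, the proportion of $Y\in\Lambda$ with $Q(Y)\in\varpi^t\mathcal O_v$ is at most $Dq^{-t}$, with $D$ independent of $t$. If $p$ is odd and $Q$ is unimodular on $\Lambda$, one may take $D=3$.*

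*Proof.* On the compact set $\Lambda\setminus\varpi\Lambda$, the map $Q$ is a submersion. So the image of Haar measure has bounded density. In the odd unimodular case, Hensel's lemma shows that this density is at most $2$.

On $\varpi^i\Lambda\setminus\varpi^{i+1}\Lambda$, the bound is multiplied by $q^{-i(d-2)}\le q^{-i}$. Summing over $i\geq0$ gives the result. $\square$

**3.2.3 *Proof of Proposition 3.2.1.*** Call $v$ *good* if all the following hold:

- $p\ge5$ and $E_v/\mathbb Q_p$ is unramified;
- $B$ is unimodular on $\mathfrak L$;
- the closure of $\mathbf G$ in $\mathrm{GL}_{N/\mathcal O_v}$ is reductive.

Almost all places are good. At a good place, $L=p\mathfrak L$ and $L^\perp=p^{-1}\mathfrak L$.

*Step 1: $n$ is such that $\varpi^n\mathfrak L\subset L$.* Then $K_v(n)=\exp(\varpi^n\mathfrak L)$. Consider the character
$$\varphi=\sum_{\rho\in\mathcal R_v(n,A)}(\dim\rho)\,\chi_\rho .$$
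It is a summand of the regular character of $K_v/K_v(n)$.

Pull characters back to $L/\varpi^n\mathfrak L$ by the exponential, and expand them in the functions $\langle X,\cdot\rangle$, for $X\in(\varpi^n\mathfrak L)^\perp/L^\perp$. By (2), every character has nonnegative coefficients. The coefficients of the regular character are all equal.

Now evaluate at the identity. We find that $\mu_v(n,A)$ is at most the proportion of $X\in(\varpi^n\mathfrak L)^\perp$ that lie in $\mathrm{Sp}(\pi)$ for some $\pi$ with $[\mathbb Q(\pi):\mathbb Q]\le A$.

For such a $\pi$, the group $\Gamma(\pi)$ has index at most $A$ in $\mathbb Z_p^\times$, by Lemma 2.1.2. Let $j$ be the minimum of $v_p(a^2-1)$ over $a\in\Gamma(\pi)$. There are at most four square roots of $1$ modulo $p^j$. So $|(\mathbb Z/p^j)^\times|\le4A$, and hence $p^j\le8A$.

Put $Y=\varpi^nX\in\mathfrak L^\perp$. Apply the invariant form $B$ to (3), for an $a$ attaining the minimum. This gives
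$$p^j\,B(Y,Y)\in\varpi^{\,n-d_v}\mathcal O_v,$$
where $d_v$ depends only on $v$, and $d_v=1$ if $v$ is good. Since $\dim\mathfrak g\ge3$, Lemma 3.2.2 yields
$$\mu_v(n,A)\le D_v\,(8A)^{[E:\mathbb Q]}\,q^{\,d_v-n},$$
with $D_v=3$ if $v$ is good.

This proves the proposition for good $v$ and $n\ge2$, because then $n-1\ge n/2$. It also proves it at the finitely many other places, where the omitted values of $n$ are covered by the bound $\mu_v\le1$.

*Step 2: $v$ is good and $n=1$.* Now $K_v/K_v(1)$ is a finite reductive group $\mathsf G$. Let $r\ge1$ be its absolute rank and $W$ its absolute Weyl group.

For an irreducible $\pi$, all constituents of $\pi^{K_v(1)}$ lie in a single geometric Lusztig series of $\mathsf G$. This is the decomposition of depth zero representations by inertial parameters, due to Lanard [La], read at a hyperspecial vertex.

Suppose that a constituent occurs in the Deligne–Lusztig character $R_{\mathsf T}^\theta$, where $\theta$ has order $h$. If $\pi^\tau\simeq\pi$, then its $\tau$-conjugate is again a constituent, and it occurs in $R_{\mathsf T}^{\tau\theta}$. So $\tau\theta$ is geometrically conjugate to $\theta$. At most $|W|$ characters of $\mathsf T$ have this property.

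The images of these automorphisms $\tau$ form a subgroup of index at most $A$ in $(\mathbb Z/h)^\times$. Thus $|(\mathbb Z/h)^\times|\le A|W|$, and therefore
$$h\le h_0:=2(A|W|)^2 .$$
The order $h$ depends only on the geometric series.

The regular character of $\mathsf G$ is
$$|W|^{-1}\sum_{w\in W}\ \sum_{\theta}R_{\mathsf T_w}^\theta(1)\,R_{\mathsf T_w}^\theta,$$
and $|R_{\mathsf T_w}^\theta(1)|=|\mathsf G|_{p'}/|\mathsf T_w|$; see [DM, Chapter 12]. The group $\mathsf T_w$ is generated by $r$ elements, so it has at most $h_0^{r+1}$ characters of order at most $h_0$. Project the regular character onto the corresponding series and evaluate at $1$. This gives
$$\mu_v(1,A)\le h_0^{\,r+1}\max_w\frac{|\mathsf G|_{p'}}{|\mathsf G|_p\,|\mathsf T_w|^2}\le h_0^{\,r+1}\,8^r\,q^{-r}.$$
For the last inequality we used $|\mathsf G|_{p'}\le(2q)^r|\mathsf G|_p$ and $|\mathsf T_w|\ge(q/2)^r$. $\square$

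**3.2.4 *Proof of Theorem D.*** Put $H_\xi=\varinjlim H^*(Y_{K(\mathfrak n)},\xi)$, and fix a neat open normal subgroup $K'\subset K$. The space $Y_{K'}$ has the homotopy type of a finite complex, by Borel and Serre. Its cochains, taken in the tower of coverings, show that $H_\xi|_{K'}$ is a subquotient of $C^\infty(K')^{\oplus c'}$ for some $c'$.

So the isotypic part of an irreducible representation $\rho'$ of $K'$ has dimension at most $c'(\dim\rho')^2$. Let $\rho$ be an irreducible representation of $K$. Summing over the distinct constituents $\rho'$ of $\rho|_{K'}$, we see that the $\rho$-isotypic part of $H_\xi$ has dimension at most $c'(\dim\rho)^2$.

Write $\mathfrak n=\prod\mathfrak p_v^{n_v}$. If $[\mathbb Q(\pi):\mathbb Q]\le A$, then every $K$-constituent of $\pi^{K(\mathfrak n)}$ has the form $\bigotimes_{v\mid\mathfrak n}\rho_v$ with $\rho_v\in\mathcal R_v(n_v,A)$. Hence
$$b_A(\mathfrak n)\le c'\,[K:K(\mathfrak n)]\prod_{v\mid\mathfrak n}\mu_v(n_v,A).$$
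Proposition 3.2.1 now gives the first assertion.

Suppose that $\mathbf G(E\otimes\mathbb R)$ has discrete series. For $\mathrm N\mathfrak n$ large, the arithmetic groups of level $K(\mathfrak n)$ are torsion free. By Harder's Gauss–Bonnet theorem [Ha], the Euler characteristic of $Y_{K(\mathfrak n)}$ is then a fixed nonzero multiple of $[K:K(\mathfrak n)]$. Therefore $b(\mathfrak n)\gg[K:K(\mathfrak n)]$.

The second assertion follows, since $(2A)^{c\,\omega(\mathfrak n)}\ll_{A,\varepsilon}(\mathrm N\mathfrak n)^\varepsilon$. $\square$

## References

[Bi1] J. Binder, *Fields of rationality of cusp forms*, Israel J. Math. 222 (2017).

[Bi2] J. Binder, *Fields of rationality of automorphic representations: the case of unitary groups*, J. Number Theory 203 (2019).

[BJ] A. Borel and H. Jacquet, *Automorphic forms and automorphic representations*, Proc. Sympos. Pure Math. 33, Part 1 (1979).

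[BS] M. Boyarchenko and M. Sabitova, *The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem*, Israel J. Math. 165 (2008).

[Br] A. Brumer, *The rank of $J_0(N)$*, Astérisque 228 (1995).

[Da] J.-F. Dat, with an appendix by M.-F. Vignéras, *Un cas simple de correspondance de Jacquet-Langlands modulo $\ell$*, Proc. London Math. Soc. 104 (2012).

[DM] F. Digne and J. Michel, *Representations of finite groups of Lie type*, first edition, Cambridge University Press, 1991.

[Ha] G. Harder, *A Gauss-Bonnet formula for discrete arithmetically defined groups*, Ann. Sci. École Norm. Sup. 4 (1971).

[HC] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, notes by S. DeBacker and P. J. Sally, Amer. Math. Soc., 1999.

[Ho] R. Howe, *Kirillov theory for compact $p$-adic groups*, Pacific J. Math. 73 (1977).

[JZ] A. Jaikin-Zapirain, *Zeta function of representations of compact $p$-adic analytic groups*, J. Amer. Math. Soc. 19 (2006).

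[La] T. Lanard, *Sur les $\ell$-blocs de niveau zéro des groupes $p$-adiques*, Compositio Math. 154 (2018).

[MS] R. Meyer and M. Solleveld, *Resolutions for representations of reductive $p$-adic groups via their buildings*, J. reine angew. Math. 647 (2010).

[MP] A. Moy and G. Prasad, *Unrefined minimal $K$-types for $p$-adic groups*, Invent. Math. 116 (1994).

[SS] P. Schneider and U. Stuhler, *Representation theory and sheaves on the Bruhat-Tits building*, Publ. Math. IHÉS 85 (1997).

[Se1] J.-P. Serre, *Répartition asymptotique des valeurs propres de l'opérateur de Hecke $T_p$*, J. Amer. Math. Soc. 10 (1997).

[Se2] J.-P. Serre, *Linear representations of finite groups*, Springer, 1977.

[ST] S. W. Shin and N. Templier, *On fields of rationality for automorphic representations*, Compositio Math. 150 (2014).

[Ts] C.-C. Tsai, *Local characters of mod-$\ell$ representations of a $p$-adic reductive group*, arXiv:2510.20509.

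[Vi] M.-F. Vignéras, *Représentations $l$-modulaires d'un groupe réductif $p$-adique avec $l\neq p$*, Progress in Math. 137, Birkhäuser, 1996.
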